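\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newenvironment{altproof}[1]{\noindent{\em Proof of {#1}}.}{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.5cm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}
\title[Nonradial solutions in every dimension]{Nonradial solutions of nonlinear scalar field equations in every dimension $N\geq 2$}
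\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equation $-\Delta u=g(u)$ has infinitely many nonradial sign-changing solutions in $H^1(\R^N)$ for every $N\geq2$ and every nonlinearity satisfying the Berestycki--Lions conditions. This completes the answer to a question of Berestycki and Lions. In this generality the result was known for $N\geq4$, while for $N=2,3$ even the existence of one nonradial solution was open. For each large $k$ we find a solution with energy of order $k^2$ whose symmetry group is $D_k\times\cO(N-2)$. The proof is a gluing construction based on degree theory. It needs no regularity of $g$ beyond continuity, and no uniqueness or nondegeneracy of positive solutions.
\end{abstract}
\maketitle

\section*{Introduction}
\setcounter{section}{1}

This paper is concerned with the problem
\begin{equation}\label{eq}
-\Delta u=g(u)\quad\hbox{in }\R^N,\ N\geq2,\qquad u\in H^1(\R^N),
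\end{equation}
where $g$ is subject only to the conditions of Berestycki and Lions \cite{BL1,BL2}, with the usual modification in the plane \cite{BGK,HIT}:
\begin{itemize}
\item[(g0)] $g\in C(\R,\R)$ is odd;
\item[(g1)] $-\infty<\liminf_{s\to0}g(s)/s\leq\limsup_{s\to0}g(s)/s<0$;
\item[(g2)] if $N\geq3$, then $\limsup_{s\to\infty}g(s)/s^{2^*-1}\leq0$ with $2^*=\frac{2N}{N-2}$;\\
if $N=2$, then $\limsup_{s\to\infty}g(s)e^{-\alpha s^2}\leq0$ for every $\alpha>0$;
\item[(g3)] the primitive $G(s):=\int_0^sg(t)\,dt$ is positive at some $\xi_0>0$.
\end{itemize}
Solutions of \eqref{eq} are profiles of standing waves of nonlinear Schr\"odinger and Klein--Gordon equations. Their energy is
$$J(u)=\int_{\R^N}\Big(\frac12|\nabla u|^2-G(u)\Big)\,dx.$$

The papers just quoted provide a positive solution and infinitely many radial ones. In \cite[Section 10.8]{BL2} Berestycki and Lions asked whether there are nonradial solutions, and how many. Under (g0)--(g3), Mederski \cite{M} found one such solution for $N\geq4$, and infinitely many for $N=4$ and $N\geq6$. Another proof is due to Jeanjean and Lu \cite{JL}. Very recently Ji and Luo \cite{JiLuo} obtained infinitely many for $N=5$. The case $N=3$ is stated as an open problem in \cite{M}. As far as we know it has remained open, and so has the case $N=2$.

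We settle the question in all dimensions. Let $D_k\subset\cO(2)$ be the symmetry group of the regular $k$-gon centred at the origin with a vertex on the first axis, and let $\Gamma_k:=D_k\times\cO(N-2)$.

\begin{Th}\label{ThMain}
Let $N\geq2$ and assume (g0)--(g3). There are $k_0$ and $C>0$ such that for every integer $k\geq k_0$ problem \eqref{eq} has a bounded, exponentially decaying, sign-changing solution $u_k$ with the following properties.\\
(a) The group of all isometries of $\R^N$ which leave $u_k$ invariant is $\Gamma_k$.\\
(b) $C^{-1}k^2\leq J(u_k)\leq Ck^2$.
\end{Th}

\begin{Cor}
Under (g0)--(g3), for every $N\geq2$, problem \eqref{eq} has infinitely many pairwise noncongruent solutions which are not radial about any point.
\end{Cor}

The range of dimensions is optimal: if $N=1$ and $g$ is locally Lipschitz, then every solution is even about some point. For $N=2,3$ our solutions have finite symmetry groups. For $N\geq4$ their symmetries differ from those in \cite{M,JL,JiLuo}.

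Two methods have been used to find nonradial solutions. The variational one goes back to Bartsch and Willem \cite{BW}, see also \cite{LU}. It works in a space of functions which change sign under a suitable isometry. It underlies \cite{M,JL,JiLuo}, and the symmetries used there require $N\geq4$. The second method is gluing. Musso, Pacard and Wei \cite{MPW} constructed $\Gamma_k$-invariant solutions for all $N\geq2$ from many distant copies of $\pm w$, where $w$ is a positive solution; see also \cite{AMPW}. Their Lyapunov--Schmidt reduction needs a differentiable nonlinearity, the nondegeneracy of $w$ and a sharp expansion of the interaction between two copies. None of these is available under (g0)--(g3). Positive solutions may be nonunique and may have flat tops, and $g(s)/s$ need not converge as $s\to0$.

From \cite{MPW} we take the mechanical idea. Bumps of equal sign attract, bumps of opposite sign repel, and so an alternating ring can be held together by positive spokes. As in Wei and Yan \cite{WY}, the large parameter is $k$. We choose a configuration in which every bump lies on a symmetry axis and neighbours are at distances of order $\log k$. It can be balanced although the forces are known only up to factors $k^{o(1)}$. Two further ingredients then replace the reduction.

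The first is a compact set of positive solutions which is isolated up to translations and has odd degree. We show that such a set always exists. Compact sets of solutions were used in place of a nondegenerate one by Byeon and Jeanjean \cite{BJ}, and local constraints on the centres of many bumps by Cerami, Passaseo and Solimini \cite{CPS}, in variational arguments for nonautonomous problems.

The second is an estimate of the force between two bumps which involves no linearization. Let $U$ be a small decaying solution of $-U''=g(U)$ on a half-line. We prove that neighbouring bumps at distance $D$ exert on each other a force of the expected sign and of size $U(D/2)^2e^{o(D)}$. The main tool is an inequality for the stress tensor of the running minimum of a solution (Lemma \ref{lem:running}).

Section \ref{sec:bumps} is devoted to the first ingredient and Section \ref{sec:interaction} to the second. Theorem \ref{ThMain} is proved in Section \ref{sec:proof}.

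We end the introduction with some conventions. Put $h:=-g$ and $H:=-G$, and fix $s_0>0$ and $0<\mu_0\leq\mu_1$ such that
\begin{equation}\label{eq:mass}
\mu_0^2\leq h(s)/s\leq\mu_1^2\quad\hbox{for }0<|s|\leq2s_0.
\end{equation}
We write $\hat x:=x/|x|$, $s^\pm:=\max\{\pm s,0\}$, $B_r:=B(0,r)$, and $|\cdot|_q$ for the $L^q$-norm. Bounded solutions belong to $W^{2,q}_{loc}$ for all $q<\infty$ and have a continuous Laplacian. The mean of such a function $u$ over $\partial B(x,r)$ equals $u(x)+\frac{r^2}{2N}\Delta u(x)+o(r^2)$, so $\Delta u$ has the usual sign at local extrema. By \eqref{eq:mass} and comparison, a solution with $|u|\leq s_0$ outside a ball decays exponentially together with its gradient.

We distinguish two cases.
\begin{itemize}
\item[(I)] There is $\xi>0$ with $g(\xi)=0<G(\xi)$. Then we redefine $g$ to be $0$ outside $[-\xi,\xi]$. By the maximum principle, decaying solutions of the new equation satisfy $|u|\leq\xi$ and solve the original one.
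\item[(II)] There is no such $\xi$. Then $G$ increases on every component of $\{s>0:G(s)>0\}$. Hence this set is a half-line $(\xi_*,\infty)$, and $g>0$ on it.
\end{itemize}

\section{A compact set of positive solutions with odd degree}\label{sec:bumps}

\subsection{The radial equation}
We use shooting arguments in the spirit of \cite{BLP} for
\begin{equation}\label{eq:ode}
u''+\frac{N-1}{r}u'+g(u)=0.
\end{equation}
The energy $E:=\frac12u'^2+G(u)$ is nonincreasing in $r$. A {\em tail starting at} $\varrho>0$ is a solution on $[\varrho,\infty)$ with $0<u\leq s_0=u(\varrho)$. By comparison,
\begin{equation}\label{eq:tail}
u(r)\leq s_0e^{-\mu_0(r-\varrho)},
\end{equation}
and $r^{N-1}u'$ increases to $0$, so that $u'<0$. Consider now a solution which crosses the level $s_0$ with $u'<0$. It {\em undershoots} if $u'$ next vanishes at a level in $(0,s_0)$. It {\em overshoots} if $u'<0$ up to and including a zero of $u$.

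Facts like the following are well known, cf.\ \cite{FLS}. We give a proof because $g$ is only continuous.

\begin{Lem}\label{lem:ode}
(a) The Cauchy problem for \eqref{eq:ode} is locally uniquely solvable at $r>0$ if $u'(r)\neq0$, and at $r=0$ if $u'(0)=0$ and $g(u(0))>0$.\\
(b) At most one tail starts at a given $\varrho$.\\
(c) Let $\tilde g$ be continuous, satisfy \eqref{eq:mass} with some constants, and differ from $g$ somewhere in $[0,s_0]$. Let $u$ solve \eqref{eq:ode} with the initial data of a tail for $\tilde g$. If $\tilde g\geq g$ on $[0,s_0]$, then $u$ undershoots. If $\tilde g\leq g$ on $[0,s_0]$, then $u$ overshoots.
\end{Lem}
\begin{proof}
Where $u'<0$, take $s=u$ as the variable and put $\phi:=r^{N-1}|u'|$. Then
\begin{equation}\label{eq:inverse}
\frac{dr}{ds}=-\frac{r^{N-1}}{\phi},\qquad\frac{d\phi^2}{ds}=2r^{2N-2}h(s).
\end{equation}
This system is locally Lipschitz in the unknowns. The case $u'>0$ is symmetric, so the first part of (a) follows.

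Near $r=0$, regard $y:=r^2$ and $z:=-u'/r$ as functions of $t:=u(0)-u$. Then $z(0)=g(u(0))/N$, $\dot y=2/z$ and $\dot z=(g/z-N)/y$. For two solutions let $Z:=z_1-z_2$ and $M:=\max_{[0,t_0]}|Z|$. We have $|y_1-y_2|\leq CMt$ and
$$\dot Z=-\frac{g}{y_1z_1z_2}Z+\Big(\frac g{z_2}-N\Big)\Big(\frac1{y_1}-\frac1{y_2}\Big).$$
Since $g/z_2-N\to0$ as $t\to0$, for small $t_0$ we get $\frac d{dt}|Z|\leq\frac ct(\frac M2-|Z|)$. Hence $|Z|\leq M/2$ and $M=0$.

For decreasing $s\in(0,s_0]$, system \eqref{eq:inverse} is cooperative in $(r,-\phi^2)$. Take two solutions with $h_1\geq h_2$, $r_1(s_0)=r_2(s_0)=\varrho$ and $\phi_1(s_0)\leq\phi_2(s_0)$. As long as both exist, $r_1\geq r_2$ and
\begin{equation}\label{eq:compare}
(\phi_2^2-\phi_1^2)(s)\geq(\phi_2^2-\phi_1^2)(s_0)+2\varrho^{2N-2}\int_s^{s_0}(h_1-h_2).
\end{equation}
For a tail, $\phi\to0$ as $s\to0$. This gives (b).

In (c), the solution $u$ cannot converge to a limit in $(0,s_0)$, so it undershoots, overshoots or is a tail. If $\tilde g\geq g$, then \eqref{eq:compare} with $u$ as the first solution shows that $u$ cannot descend to the level $0$. If $\tilde g\leq g$, then \eqref{eq:compare} with $u$ as the second solution shows that its $\phi$ stays away from $0$.
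\end{proof}

By the Arzel\`a--Ascoli theorem, solutions depend continuously on the data and on $g$ on compact intervals on which (a) gives uniqueness.

\subsection{Minimizers below an obstacle}
The end points for the shooting will come from minimization under the Pohozaev constraint, cf.\ \cite{BL1,BGK,Shatah}. Let $b>0$ be such that $\max_{[0,b]}G>0$, let $\Lambda\geq0$, and set
$$\cA_b:=\Big\{u\in H^1(\R^N)\setminus\{0\}:|u|\leq b,\ 2N\int G(u)\geq(N-2)|\nabla u|_2^2\Big\},$$
$$I_\Lambda(u):=|\nabla u|_2^2+\Lambda|u|_\infty.$$

\begin{Lem}\label{lem:min}
$I_\Lambda$ has a nonnegative, radial, nonincreasing minimizer on $\cA_b$. Every such minimizer $v$ has the following properties, after a dilation if $N=2$. There is $\bar r\geq0$ such that $v=s:=|v|_\infty$ on $[0,\bar r]$, $v'(\bar r)=0$, and $v$ solves \eqref{eq:ode} with $v'<0<v$ on $(\bar r,\infty)$. Moreover $G(s)>0$, and:\\
(a) if $\Lambda>0$, then $\bar r>0$ and $g(s)>0$;\\
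(b) if $\Lambda=0$ and $s<b$, then $v$ solves \eqref{eq}.
\end{Lem}
\begin{proof}
A function with a large plateau has $\int G(u)>0$, and a dilation of it lies in $\cA_b$. By \eqref{eq:mass}, every $u\in\cA_b$ satisfies
$$(N-2)|\nabla u|_2^2+|u|_2^2\leq C\,|\{|u|>s_0\}|.$$
If $N\geq3$, this and the Sobolev inequality bound the measure on the right from above and away from $0$ along a minimizing sequence. If $N=2$, we make the measure equal to $1$ by a dilation. After Schwarz symmetrization, a subsequence $(u_j)$ converges to some $v\neq0$, weakly in $H^1$ and locally uniformly in $r>0$. Outside a fixed ball $G(u_j)\leq0$, so $\int G(v)\geq\limsup\int G(u_j)$. Thus $v$ is a minimizer.

Let now $v$ be any minimizer as in the statement. Then $s>2s_0$. Let $\bar r\geq0$ be the radius of $\{v=s\}$. Fix a radial test function $\vp_0$ supported in $\{0<v<s_0\}$ with $\int g(v)\vp_0>0$. The function $v$ minimizes $|\nabla u|_2$ among all $u\neq0$ with $|u|\leq s$ and $\int G(u)\geq\int G(v)$. Hence there is a multiplier $\vartheta\geq0$ such that
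$$\int\nabla v\cdot\nabla\vp\geq\vartheta\int g(v)\vp\quad\hbox{if }\vp\in H^1(\R^N),\ |v+\vp|\leq s.$$
The choice $\vp=-v$ gives $\vartheta>0$. So $-\Delta v=\vartheta g(v)$ for $|x|>\bar r$, $-\Delta v\leq\vartheta g(v)$ in $\R^N$, and $v>0$ by \eqref{eq:mass}. If $\bar r>0$, the inequality forces $v'(\bar r+)=0$. If $\bar r=0$, the equation holds across the origin, which has zero capacity.

On both sides of $\bar r$ we have
\begin{equation}\label{eq:poh}
\big(r^N(v'^2+2\vartheta G(v))\big)'=r^{N-1}\big(2N\vartheta G(v)-(N-2)v'^2\big).
\end{equation}
Hence $2N\vartheta\int G(v)=(N-2)|\nabla v|_2^2$. If $N\geq3$, equality holds in the constraint, since otherwise we could contract $v$. Thus $\vartheta=1$. If $N=2$, we obtain $\vartheta=1$ by a dilation.

If $v'(r_1)=0$ for some $r_1>\bar r$, then $\min\{v,v(r_1)\}\in\cA_b$ by \eqref{eq:poh}, and this contradicts minimality. So $v'<0$ on $(\bar r,\infty)$. It follows that $g(s)\geq0$ and $G(s)=E(\bar r)>E(\infty)=0$. In (b) the obstacle is inactive, so the equation holds everywhere.

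Finally, suppose that $\Lambda>0$ and $\bar rg(s)=0$. For $v_t:=\min\{v,s-t\}$ we have
$$\int G(v)-\int G(v_t)=\int_{s-t}^sg(\sigma)|\{v>\sigma\}|\,d\sigma=o(t).$$
Adding $o(t)\vp_0$ to $v_t$ and dilating by a factor $1+o(t)$, we get an element of $\cA_b$ at which $I_\Lambda\leq I_\Lambda(v)-\Lambda t+o(t)$. This contradiction proves (a).
\end{proof}

Minimizers with the properties listed in Lemma \ref{lem:min} will be called {\em normalized}. For a function $v$ which crosses the level $s_0$ on a single sphere about the origin, $\varrho(v)$ denotes the radius of that sphere.

In Case (II), let $u_\alpha$ solve \eqref{eq:ode} with $u_\alpha(0)=\alpha>\xi_*$ and $u_\alpha'(0)=0$. Let $W$ be the set of $\alpha>\xi_*$ such that $u_\alpha'<0$ on some interval $(0,\varrho]$ with $u_\alpha(\varrho)=s_0$. By Lemma \ref{lem:ode}(a), $W$ is open and $\varrho$ is continuous on $W$.

\begin{Lem}\label{lem:interval}
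In Case (II) there is an interval $[\alpha_1,\alpha_2]\subset W$ such that $u_\alpha$ undershoots for one end point and overshoots for the other.
\end{Lem}
\begin{proof}
Let $v$ be a normalized minimizer of $I_0$ on $\cA_b$ with $b\geq\xi_0$, and let $s=v(0)$. Then $|\nabla v|_2$ is bounded independently of $b$. So is $\varrho(v)$, because \eqref{eq:tail} gives $|\nabla v|_2^2\geq c\varrho(v)^{N-1}$. Put $\gamma:=\max_{[0,s]}g$. From $-\Delta v\leq\gamma$ we get $v\geq s/2$ for $r\leq r_s:=(Ns/\gamma)^{1/2}$. Therefore
$$\int v^{2^*}\geq c\Big(\frac{s^{2^*-1}}\gamma\Big)^{N/2}\ \hbox{ if }N\geq3,\qquad|\nabla v|_2^2\geq\frac{2\pi(s/2-s_0)^2}{\log(\varrho(v)/r_s)}\ \hbox{ if }N=2.$$
By (g2), $s<b_0$ for some $b_0\geq\xi_0$ independent of $b$.

Let $Y$ be the set of heights $v(0)$ of the normalized minimizers of $I_0$ on $\cA_{b_0}$. By Lemma \ref{lem:min}(b), $Y\subset W$. The bounds above and \eqref{eq:tail} make the set of these minimizers compact in $H^1\cap L^\infty$, so $Y$ is compact. Let $W_0$ be the component of $W$ containing $\min Y$, and choose $b\in W_0$ with $b>\max(Y\cap W_0)$ and $b<b_0$. The minima of $I_0$ on $\cA_b$ and on $\cA_{b_0}$ agree. Hence every normalized minimizer on $\cA_b$ has its height in $W_0\cap(0,b)$.

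Let $\chi\neq0$ be continuous, odd, nonnegative on $[0,\infty)$ and supported in $\{s_0/3\leq|s|\leq s_0/2\}$. For small $|\eps|$, let $v_\eps$ be a normalized minimizer of the problem with this $b$, with $\Lambda=0$ and with $g+\eps\chi$ in place of $g$. Correcting a minimizer for $g$ by $O(\eps)\vp_0$ and a dilation, we see that $\limsup_{\eps\to0}I_0(v_\eps)\leq\min_{\cA_b}I_0$. As before, the $v_\eps$ are precompact in $H^1\cap L^\infty$. Their limits as $\eps\to0$ are normalized minimizers for $g$.

Thus $\alpha:=v_\eps(0)\in W_0\cap(0,b)$ for small $|\eps|$. By Lemma \ref{lem:min}(b), $v_\eps=u_\alpha$ down to the level $s_0$. By Lemma \ref{lem:ode}(c), $u_\alpha$ undershoots if $\eps>0$ and overshoots if $\eps<0$.
\end{proof}

\subsection{Bumps}
A {\em bump} is a positive decaying solution $w$ of \eqref{eq} for which there is $\bar r\geq0$ such that $w$ is radial with $w'<0$ on $\{|x|>\bar r\}$, $w'(\bar r)=0$, and $w\geq w(\bar r)$ in $B_{\bar r}$. For a bump $G(w(\bar r))=E(\bar r)>0$. So $w(\bar r)>2s_0$ and $\varrho(w)$ is defined. Hopf's lemma, applied from inside $B_{\bar r}$, shows that
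\begin{equation}\label{eq:hopf}
g(w(\bar r))>0\quad\hbox{implies}\quad\bar r=0.
\end{equation}

For continuous $g$ we replace moving planes by Brock's continuous Steiner symmetrization $f\mapsto f^t$, $t\geq0$, in a given direction. We use the following facts from \cite{Brock}. They are collected in \cite[Remark 3 and Lemmas 1, 2]{Brock2}.
\begin{itemize}
\item[(B1)] $f^t$ is equimeasurable with $f$, and $\psi(f^t)=(\psi(f))^t$ for bounded nondecreasing $\psi$ with $\psi(0)=0$.
\item[(B2)] If $f\geq0$ is Lipschitz and supported in $B_R$, then so is $f^t$. Moreover $|f^t-f|\leq|\nabla f|_\infty Rt$ and $|\nabla f^t|_2\leq|\nabla f|_2$.
\item[(B3)] Suppose in addition that $f$ is of class $C^1$ on $\{f>0\}$, and that $|\nabla f|_2^2-|\nabla f^t|_2^2=o(t)$ for every direction. Then $\{f>0\}$ is the disjoint union of a set of critical points and at most countably many annuli $\{r_i<|x-z_i|<R_i\}$. On each annulus $f$ is radial about $z_i$ with negative radial derivative, and in $B(z_i,r_i)$ it is not smaller than on $\partial B(z_i,r_i)$.
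\end{itemize}
As in \cite{Brock2,DER}, we apply (B3) to truncations.

\begin{Lem}\label{lem:sym}
Let $u$ be a positive bounded solution of $-\Delta u=g(u)$ in $\R^N$. If $u\leq s_0$ outside $B_R$ and $\nabla u\neq0$ on $\partial B_R$, then $u$ is a translate of a bump.
\end{Lem}
\begin{proof}
Write $u=\sum_{j\geq j_0}f_j$, where $f_j:=\min\{(u-2^{-j})^+,2^{-j}\}$. Harnack's inequality gives $|\nabla u|\leq Cu$. So $|\nabla f_j|\leq C2^{-j}$, and $f_j$ is supported in a ball of radius $C(1+|j|)$. By (B1) and (B2), $u^t=\sum f_j^t\in H^1(\R^N)$ and $|u^t-u|_1+|u^t-u|_\infty\leq Ct$. Since $\int G(u^t)=\int G(u)$,
\begin{align*}
\sum_j\big(|\nabla f_j|_2^2-|\nabla f_j^t|_2^2\big)&=|\nabla u|_2^2-|\nabla u^t|_2^2\leq2\int\nabla u\cdot\nabla(u-u^t)\\
&=2\int\big(G(u^t)-G(u)-g(u)(u^t-u)\big)=o(t).
\end{align*}
The terms on the left are nonnegative, so (B3) applies to $(u-\eps)^+$ with $\eps=2^{-j}$.

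For small $\eps$, the connected set $\partial B_R$ lies in one of the annuli, say $\{\bar r<|x-z|<R'\}$. Then $B_R\subset B(z,R')$, so $u$ is subharmonic outside $B(z,R')$. By Hopf's lemma, $\nabla u\neq0$ on $\partial B(z,R')$. Boundary points of the annulus which lie in $\{u>\eps\}$ belong to no other annulus, so they are critical. Hence $u=\eps$ on the outer boundary and $\nabla u=0$ on the inner one. The point $z$ and the radius $\bar r$ do not depend on $\eps$, and we let $\eps\to0$.
\end{proof}

In Case (I), fix a normalized minimizer $v_*$ of $I_1$ on $\cA_\xi$. Let $r_*>0$ be the radius of its plateau and $\varrho_*:=\varrho(v_*)$. Let $\cK$ be the set of all bumps $w$ such that
\begin{equation}\label{eq:side}
\varrho(w)\leq\varrho_*\ \hbox{ in Case (I)},\qquad\alpha_1\leq w(0)\leq\alpha_2\ \hbox{ in Case (II)}.
\end{equation}

\begin{Lem}\label{lem:K}
The inequalities in \eqref{eq:side} are strict on $\cK$, the radius $\varrho$ is bounded on $\cK$, and $\cK$ is compact in $C^1_{loc}(\R^N)$.
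\end{Lem}
\begin{proof}
In Case (I), a bump with $\varrho(w)=\varrho_*$ would agree with $v_*$ for $|x|\geq r_*$, by Lemma \ref{lem:ode}. This contradicts \eqref{eq:hopf} and Lemma \ref{lem:min}(a). In Case (II), \eqref{eq:hopf} shows that every bump is one of the $u_\alpha$, and the first two claims follow from Lemma \ref{lem:interval}.

In both cases $\cK$ is bounded in $L^\infty$, hence precompact in $C^1_{loc}$. A limit is a positive solution which, for large $|x|$, is radial, is at most $s_0$ and has negative radial derivative. It is a bump by Lemma \ref{lem:sym}, and it satisfies \eqref{eq:side}.
\end{proof}

\subsection{Computation of the degree}
Mollify the even function $g(s)/s$ and multiply the result by $s$. This gives smooth odd functions $g_j\to g$, locally uniformly, which satisfy \eqref{eq:mass} for $|s|\leq s_0$. In Case (I) they vanish for $|s|\geq\xi+1$. Consider
\begin{equation}\label{eq:ball}
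-\Delta u=g_j(u),\quad u>0\ \hbox{ in }B_{R_j},\qquad u=0\ \hbox{ on }\partial B_{R_j}.
\end{equation}
By \cite{GNN} and Hopf's lemma, the solutions are radial with $u'<0$ on $(0,R_j]$.

The first zero of the regular radial solution with $u(0)=\alpha$ is a smooth function of $\alpha$ on the open set where it exists. We take $R_j\to\infty$ to be regular values of these functions. By Sard's theorem, this excludes only a null set of radii for each $j$. Then the linearization of \eqref{eq:ball} at a solution has no radial kernel.

In a half-ball $\{x\cdot e>0\}\cap B_{R_j}$, the function $-\partial_eu$ is a positive solution of the linearized equation which does not vanish on the whole boundary. So the linearized operator is positive definite on functions which are odd in any given direction. In particular its kernel consists of radial functions, and is therefore trivial.

\begin{Lem}\label{lem:count}
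For large $j$, the set $\cK_j$ of solutions of \eqref{eq:ball} satisfying \eqref{eq:side} has an odd number of elements. Every sequence $u_j\in\cK_j$ has a subsequence converging in $C^1_{loc}$ to an element of $\cK$. In particular $\cK\neq\emptyset$.
\end{Lem}
\begin{proof}
The values $u_j(0)>s_0$ and the radii $\varrho(u_j)$ are bounded. In Case (II) the bound for the radii follows from $[\alpha_1,\alpha_2]\subset W$. So a subsequence converges to a positive, radial, nonincreasing, decaying solution. This is a bump satisfying \eqref{eq:side}. For the count we use \eqref{eq:ode} with the nonlinearity $g_j(u^+)$, and we write $R=R_j$.

{\em Case (II).} Let $M(\alpha)$ be the value at $R$ of the solution with $u(0)=\alpha$, $u'(0)=0$. The zeros of $M$ in $[\alpha_1,\alpha_2]$ correspond to the elements of $\cK_j$. By the choice of $R$, $M$ changes sign at each of them. Let $j$ be large. At the overshooting end point $M<0$. At the other one the energy becomes negative while the solution is still positive, so the solution never vanishes and $M>0$.

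{\em Case (I).} For $\beta>0$, let $y_\beta$ be the solution on $(0,R]$ with $y_\beta(R)=0$ and $y_\beta'(R)=-\beta$. As $r$ decreases, $r^{N-1}|y_\beta'|$ increases until $y_\beta$ reaches $s_0$, which happens at some radius $\varrho_\beta>0$. The map $\beta\mapsto\varrho_\beta$ is continuous. It is injective, since by \eqref{eq:inverse} and \eqref{eq:compare} two solutions with the same $\varrho$ and different slopes there have different first zeros. It tends to $0$ as $\beta\to0$ and to $R$ as $\beta\to\infty$. So there is $\beta_*$ such that $\varrho_\beta\leq\varrho_*$ exactly when $\beta\leq\beta_*$. Put
$$M(\beta):=\lim_{r\to0}r^{N-1}y_\beta'(r)=-R^{N-1}\beta+\int_0^Rr^{N-1}g_j(y_\beta^+)\,dr.$$
This function is continuous, and it vanishes if and only if $y_\beta$ solves \eqref{eq:ball}.

Gronwall's inequality gives $r^{N-1}|y_\beta-y_{\beta'}|\leq C_j|\beta-\beta'|$ on $(0,R]$. So we may differentiate under the integral at a zero of $M$, and from the right at $\beta=0$. We get $M'(\beta)=\lim_{r\to0}r^{N-1}\vp'(r)$, where $\vp$ solves the linearized equation with $\vp(R)=0$ and $\vp'(R)=-1$. At a zero of $M$ this limit is not $0$, because there is no radial kernel. At $\beta=0$ it is negative, because $g_j'(0)<0$. It remains to show that $M(\beta_*)>0$ for large $j$.

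As $j\to\infty$, subsequences of $y:=y_{\beta_*}$ converge in $C^1_{loc}(0,\infty)$. By Lemma \ref{lem:ode} every limit equals $v_*$ on $[r_*,\infty)$, and so it has a negative second derivative at $r_*$. Hence for large $j$ the function $y$ has a largest critical point $r_1$, which is close to $r_*$, and $y''(r_1)<0$. Let $G_j$ be the primitive of $g_j(s^+)$ vanishing at $0$. The monotonicity of the energy on $[r_1,R]$ gives $G_j(s)\leq G_j(y(r_1))=E(r_1)$ for all $s\leq y(r_1)$. To the left of $r_1$ we therefore have $\frac12y'^2\geq E(r)-E(r_1)>0$ as long as $y\leq y(r_1)$. So $y'>0$ on $(0,r_1)$, and $y'$ stays away from $0$ near the origin. The first fact gives $M(\beta_*)\geq0$, and the second excludes equality.
\end{proof}

By Lemma \ref{lem:K} and \eqref{eq:tail} we can fix $R_0>4$ such that $w\leq s_0/2$ for $|x|\geq R_0-4$ and all $w\in\cK$. Fix a radial nonincreasing $\zeta\in C_c^\infty(B_{R_0-1})$ equal to $1$ on $B_{R_0-3}$. Put
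$$d_\cK(u):=\inf_{w\in\cK}\max_{|x|\leq R_0}|u-w|,\qquad A(u):=-\int u\,D^2\zeta\,dx.$$
For $w\in\cK$, the matrix $A(w)=\int\nabla w\otimes\nabla\zeta$ is a positive multiple of the identity. Hence there is $c>0$ such that, for small $\delta\in(0,s_0/2)$,
\begin{equation}\label{eq:near}
d_\cK(u)\leq\delta\quad\hbox{implies}\quad A(u)\geq c\,\mathrm{Id},\quad u>0\hbox{ on }\overline B_{R_0},\quad u(0)>s_0.
\end{equation}

\begin{Lem}\label{lem:isolated}
The following holds if $\delta$ is small enough. Let $d_\cK(u)\leq\delta$, $|u|\leq s_0$ outside $B_{R_0}$, $\lambda\in\R^N$, and
$$-\Delta u=g(u)+\lambda\cdot\nabla\zeta\ \hbox{ in }\R^N,\qquad\int u\nabla\zeta=0.$$
Then $\lambda=0$ and $u\in\cK$.
\end{Lem}
\begin{proof}
Multiplying the equation by $\nabla u$ and integrating, we get $A(u)\lambda=0$. So $\lambda=0$, and $u>0$ by the maximum principle.

Suppose that there are such solutions $u_j\notin\cK$ with $d_\cK(u_j)\to0$. We may assume that $u_j\to w\in\cK$ in $C^1_{loc}(B_{R_0})$. Lemma \ref{lem:sym} with $R=R_0-2$ gives $u_j=w_j(\cdot-z_j)$ with bumps $w_j$. For $|x|=R$, the line through $x$ in the direction $\nabla u_j(x)$ contains $z_j$. Therefore $z_j\to0$. Since $\int w_j\nabla\zeta=0$,
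$$0=\int w_j\big(\nabla\zeta(\cdot+z_j)-\nabla\zeta\big)=-(A(w)+o(1))z_j.$$
So $z_j=0$ for large $j$. Now $u_j$ is a bump, and it satisfies \eqref{eq:side} because $w$ does so strictly. This is a contradiction.
\end{proof}

From now on $\delta$ is fixed. For a bounded smooth open set $\Om$, let $K_\Om$ be the inverse of $-\Delta+\mu_1^2$ on $\Om$ with Dirichlet conditions. Functions are extended by zero outside $\Om$. Let $X_j$ be the space of continuous functions vanishing outside $B_{R_j}$ which are even in $x_2$ and $\cO(N-2)$-invariant in $(x_3,\dots,x_N)$. Define
\begin{gather*}
\cV_j:=\{(u,\lambda)\in X_j\times\R:\ d_\cK(u)<\delta,\ |\lambda|<1,\ |u(x)|<s_0\hbox{ for }|x|\geq R_0\},\\
\Psi_j(u,\lambda):=\Big(u-K_{B_{R_j}}\big(g_j(u)+\mu_1^2u+\lambda\partial_1\zeta\big),\ \int u\,\partial_1\zeta\Big).
\end{gather*}

\begin{Prop}\label{prop:degree}
For large $j$, the Leray--Schauder degree $\deg(\Psi_j,\cV_j,0)$ is defined and odd.
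\end{Prop}
\begin{proof}
Let $(u_j,\lambda_j)\in\overline\cV_j$ be zeros of $\Psi_j$. By symmetry $\int u_j\nabla\zeta=0$. By Lemma \ref{lem:isolated}, $\lambda_j\to0$ and subsequences of $u_j$ converge in $C^1_{loc}$ to elements of $\cK$. The maximum principle gives $0<u_j<s_0$ for $R_0\leq|x|<R_j$. So for large $j$ there is no zero on $\partial\cV_j$. By Lemmas \ref{lem:K} and \ref{lem:count}, the zeros with $\lambda=0$ are exactly the points of $\cK_j\times\{0\}$.

These zeros are nondegenerate. Indeed, let $-\Delta\vp-g_j'(u)\vp=\mu\partial_1\zeta$ and $\int\vp\,\partial_1\zeta=0$. The quadratic form of the linearized operator vanishes on the part of $\vp$ which is odd in $x_1$. So this part is $0$, hence $\mu=0$, and then $\vp=0$. Thus $\cK_j\times\{0\}$ contributes an odd number to the degree.

The remaining zeros form two compact sets, according to the sign of $\lambda$. The involution $(u,\lambda)\mapsto(u(-x_1,x_2,\dots,x_N),-\lambda)$ commutes with $\Psi_j$, preserves $\cV_j$ and exchanges these sets. Hence their contributions are equal.
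\end{proof}

\section{Interaction of distant bumps}\label{sec:interaction}

In this section we consider a sequence of data, whose index is suppressed. Each term consists of a number $L$, a ball $\Om$, a finite set $P\subset\Om$ with signs $\sigma_p=\pm1$, and a continuous function $u$ vanishing outside $\Om$. We put $u_p:=\sigma_pu(\cdot+p)$, $P_\pm:=\{p:\sigma_p=\pm1\}$ and $d(x):=\dist(x,P)$. We assume:
\begin{itemize}
\item[(H1)] $L\to\infty$, $\dist(P,\partial\Om)/L\to\infty$, and $|p-q|\geq cL$ for distinct $p,q\in P$;
\item[(H2)] $|u|\leq s_0$ and $\Delta u=h(u)$ in $\Om\setminus\bigcup_{p\in P}\overline B(p,R_0)$;
\item[(H3)] for any choice of $p\in P$, every subsequence of $u_p$ has a further subsequence converging in $C^1_{loc}(\R^N)$ to an element of $\cK$.
\end{itemize}
The constants $c,C>0$ do not depend on the index, and all assertions concern large indices. For $b>0$ we write $a\approx b$ if $a=e^{o(L)}b$. The points in the statements below may depend on the index in an arbitrary way, so the estimates are uniform.

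Let $U$ solve $U'=-\sqrt{2H(U)}$ on $[0,\infty)$ with $U(0)=s_0$, and put $\Upsilon(D):=U(D/2)^2$. Then $U''=h(U)$ and
\begin{equation}\label{eq:rates}
\mu_0\leq-(\log U)'\leq\mu_1,\qquad\mu_0\leq-(\log\Upsilon)'\leq\mu_1.
\end{equation}

\begin{Lem}\label{lem:size}
(a) For every $\eta\in(0,1)$ we have $u^\pm(x)\leq C_\eta U\big((1-\eta)\dist(x,P_\pm)\big)$ in $\R^N$.\\
(b) Let $p\in P_\pm$, $|x-p|\leq CL$ and $\dist(x,P_\mp)\geq|x-p|+cL$. Then $\pm u(x)\geq e^{o(L)}U(|x-p|)$.
\end{Lem}
\begin{proof}
Since $g$ is odd, it suffices to treat the upper signs.

(a) Let $u(z)>0$ and $R:=\dist(z,P_+)-R_0>0$. On $\overline B(z,R)$ put $f:=U^{-1}(u)\geq0$ where $u>0$, and $f:=\infty$ elsewhere. Where $u>0$,
$$\Delta f=\frac{h(u)}{\sqrt{2H(u)}}\big(|\nabla f|^2-1\big),\qquad\frac{h(u)}{\sqrt{2H(u)}}\geq\frac{\mu_0^2}{\mu_1}.$$
At an interior minimum of $f+(1-\eta)\sqrt{|x-z|^2+M^2}$ we would have $-N/M\leq\Delta f\leq-\eta\mu_0^2/\mu_1$. This is false for large $M=M_\eta$. So the minimum is attained on the boundary, and $f(z)\geq(1-\eta)(R-M)$. Since $u$ is bounded, (a) follows from \eqref{eq:rates}.

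(b) Let $\eps:=c/6$ and let $\eta\in(0,1/4)$ be small. We claim that there is $M=M_\eta$ with the following property. Suppose that $U(t)$ is smaller than all values of $u$ on the balls $\overline B(q,R_0)$, $q\in P_+$, that $B(z,4\eps L)\subset\Om$, and that
$$u\geq U(t)\hbox{ on }\overline B(z,M),\qquad u\geq-\tau\hbox{ on }\overline B(z,3\eps L),\quad\hbox{where }\tau:=U(t+2\eps L).$$
Then
\begin{equation}\label{eq:step}
u(y)\geq U\big(t+(1+\eta)|y-z|\big)\quad\hbox{for }|y-z|\leq\tfrac32\eps L.
\end{equation}

To prove this, let
$$Q(s):=2(1+\eta)H(s)+4\mu_1^2\tau(s+2\tau),\qquad\Phi(s):=\int_{\min\{s,U(t)\}}^{U(t)}Q^{-1/2}.$$
On $[-\tau,s_0]$ we have $Q\geq4\mu_1^2\tau^2$ and $\frac12Q'-h=\eta h+2\mu_1^2\tau\geq c_\eta\sqrt Q$. Moreover $\Phi(-\tau)\leq2\eps L+C$. So $\Phi(u(y))-|y-z|\leq0$ for $|y-z|\leq M$ and for $|y-z|=3\eps L$. At a positive maximum of this function we have $-\tau\leq u<U(t)$. Hence the equation holds there, and $|\nabla u|^2=Q(u)$. Therefore
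$$\frac{N-1}M\geq\Delta\Phi(u)=\frac{\frac12Q'(u)-h(u)}{\sqrt{Q(u)}}\geq c_\eta,$$
which is false for large $M$. Thus $\Phi(u(y))\leq|y-z|$. For $U(t+1.9\eps L)\leq s\leq s_0$ we have $\tau=o(s)$, and so $Q(s)\leq2(1+\eta)^2H(s)$. This gives \eqref{eq:step}.

Now divide the segment $[p,x]$ by points $z_0=p,z_1,\dots$ into a bounded number of pieces of length at most $\eps L$. Apply the claim successively at $z_i$ with $t_i=(1+\eta)|z_i-p|+O(1)$, starting from (H3). The triangle inequality gives $\dist(z_i,P_-)\geq|z_i-p|+6\eps L$. So for small $\eta$ the hypothesis $u\geq-\tau$ follows from (a) at every step. We obtain $u(x)\geq U((1+\eta)|x-p|+C_\eta)$, and $\eta$ is arbitrary.
\end{proof}

By (a) and elliptic estimates, for $x\in\overline\Om$ with $d(x)\geq R_0+2$,
\begin{equation}\label{eq:C1}
\|u\|_{C^{1,3/4}(B(x,1)\cap\Om)}\leq C_\eta U\big((1-\eta)d(x)\big).
\end{equation}

Next we determine the direction of $\nabla u$. We double the variables, as in \cite{IL}, and couple the two points by a similarity, an idea related to the sup-convolutions of variable radius in \cite{Caf}. The function $h$ is then evaluated at one level only, so its regularity plays no role.

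\begin{Lem}\label{lem:direction}
Let $p\in P$, $cL\leq|\bar x-p|\leq CL$ and $\dist(\bar x,P\setminus\{p\})\geq|\bar x-p|+cL$. Then $\nabla u(\bar x)\neq0$ and
$$\sigma_p\frac{\nabla u(\bar x)}{|\nabla u(\bar x)|}+\frac{\bar x-p}{|\bar x-p|}\to0.$$
\end{Lem}
\begin{proof}
We may assume that $p=0$, $\sigma_p=1$, $\bar x=|\bar x|e_1$ and $|\bar x|/L\to t$. Put $\psi(x):=|x|+M(|x|-x_1)$. Fix $M$ so large, and $t''>t'>t$ so close to $t$, that $\{\psi\leq t''L\}$ lies within distance $cL/4$ of the segment $[0,\bar x]$. We have
$$\hat x\cdot\nabla\psi\geq1,\qquad|\nabla\psi|\leq C,\qquad|D^2\psi|\leq C/|x|.$$
Let $Z:=\{\psi\leq t''L,\ |x|\geq r_1\}$, where $r_1\geq R_0+2$ is chosen below. By Lemma \ref{lem:size} and Harnack's inequality,
\begin{equation}\label{eq:onZ}
u(x)\approx U(|x|),\qquad|\nabla u|\leq Ch(u)\qquad\hbox{on }Z.
\end{equation}
Fix $\eps\in(0,1/4)$ with $\eps|\nabla\psi|\leq1/2$. We claim that, for small $\gamma>0$ and large $r_1$,
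\begin{equation}\label{eq:claim}
u(y)<u(x)\quad\hbox{if }x,y\in Z\hbox{ and }|y|-|x|-\eps|y-x|\geq e^{\gamma(\psi(x)-t'L)}.
\end{equation}

Suppose not. Then there is $\kappa\geq1$ such that the maximum of
$$\Theta(x,y):=|y|-|x|-\eps|y-x|-\vp(x),\qquad\vp:=\kappa e^{\gamma(\psi-t'L)},$$
over $\{(x,y)\in Z\times Z:u(y)\geq u(x)\}$ equals $0$. Let $(x,y)$ be a maximum point.

We first check that $x$ and $y$ are interior points of $Z$. By \eqref{eq:onZ}, $|y|-|x|=o(L)$. Hence $|y-x|=o(L)$ and $\vp(x)=o(L)$, so $\psi(x),\psi(y)\leq t'L+o(L)$. Suppose that $|x|=r_1$ along a subsequence. Then $y$ is bounded, by (H3) and Lemma \ref{lem:size}(a). The $C^1_{loc}$-convergence in (H3) gives
$$u(y)-u(x)\leq-c(|y|-|x|)+o(1)|y-x|<0,$$
a contradiction. So $|y|>|x|>r_1$.

Put $r:=|x|$, $l:=|y-x|\geq\vp(x)$, $\omega:=(y-x)/l$ and
$$a:=-\nabla_x\Theta=\hat x-\eps\omega+\nabla\vp,\qquad b:=\nabla_y\Theta=\hat y-\eps\omega.$$
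Since $b\neq0$, we have $u(y')\leq u(x')$ for all nearby pairs with $\Theta(x',y')\geq0$. In particular $u(y)=u(x)$, and $\Lambda:=-\nabla u(y)\cdot b/|b|^2$ satisfies $0\leq\Lambda\leq Ch(u(x))$.

Let $\mu:=|a|/|b|$. Let $S$ be $\mu$ times a rotation in a plane containing $a$ and $b$, chosen so that $S^Tb=a$. Then $|S-\mathrm{Id}|\leq C|a-b|$. The function $\vartheta(z):=\Theta(x+z,y+Sz)$ vanishes at $0$ together with its gradient. By the implicit function theorem, $\Theta(x+z,y(z))=0$ for some $y(z)=y+Sz-\vartheta(z)b/|b|^2+O(|z|^3)$. Therefore
$$0\geq u(y(z))-u(x+z)=u(y+Sz)-u(x+z)+\Lambda\vartheta(z)+o(|z|^2).$$
Averaging over small spheres gives $(\mu^2-1)h(u(x))+\Lambda\Delta\vartheta(0)\leq0$. Hence
\begin{equation}\label{eq:twopoint}
\mu^2-1\leq C(\Delta\vartheta(0))^-.
\end{equation}

Let $\beta:=\eps|\hat x-\hat y|^2/l$. Since $(y-x)\cdot(\hat y-\hat x)=\frac12(|x|+|y|)|\hat x-\hat y|^2$, we have
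$$|a|^2-|b|^2\geq2\eps\omega\cdot(\hat y-\hat x)+2\nabla\vp\cdot(\hat x-\eps\omega)\geq2r\beta+\gamma\vp.$$
Thus $\mu^2-1\geq r\beta+\gamma\vp/2$. On the other hand, using $\mu\geq1$ and $\vp\leq l$,
\begin{align*}
-\Delta\vartheta(0)&\leq(N-1)\Big(\frac1{|x|}-\frac{\mu^2}{|y|}\Big)+C\eps\frac{|a-b|^2}l+\Delta\vp\\
&\leq C\Big(\frac{|y|-|x|}{|x||y|}+\beta+\gamma^2\vp+\frac{\gamma\vp}r\Big).
\end{align*}
Recall that $|y|-|x|=\eps l+\vp$. If $\vp\geq\eps l$, the first term in the last bracket is at most $2\vp/r^2$. Otherwise $|x||y||\hat x-\hat y|^2=l^2-(|y|-|x|)^2\geq\frac34l^2$, and that term is at most $3\beta$. So \eqref{eq:twopoint} yields
$$r\beta+\gamma\vp/2\leq C\beta+C(\gamma^2+\gamma/r+1/r^2)\vp,$$
with $C$ independent of $\gamma$ and $r_1$. This is impossible if we choose first $\gamma$ small and then $r_1$ large. The claim \eqref{eq:claim} follows.

By Harnack's inequality, a subsequence of $u(\bar x+\cdot)/u(\bar x)$ converges in $C^1_{loc}(\R^N)$ to some $v>0$ with $\Delta v\geq\mu_0^2v$. At bounded distance from $\bar x$ the exponential in \eqref{eq:claim} tends to $0$. Hence $v(z')\leq v(z)$ whenever $z_1'-z_1>\eps|z'-z|$. As $\eps$ is arbitrarily small, $v$ is a nonincreasing function of $z_1$ alone. It is strictly convex, so $v'(0)<0$. This proves the lemma.
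\end{proof}

The {\em stress tensor} of a function $f$ is
$$T(f):=\nabla f\otimes\nabla f-\Big(\frac12|\nabla f|^2+H(f)\Big)\mathrm{Id}.$$
For $f\in W^{2,q}_{loc}$ with $q>N$ it satisfies
\begin{equation}\label{eq:divT}
\dv T(f)=(\Delta f+g(f))\nabla f.
\end{equation}
We have no control of $\nabla u$ halfway between two bumps, where $u$ might oscillate. The next lemma shows that such oscillations affect the flux of $T$ with a definite sign.

\begin{Lem}\label{lem:running}
Let $\Sigma$ be an open $(N-1)$-dimensional disc, $e$ a unit vector transversal to it, and $Q:=\{y+se:y\in\Sigma,\ |s|<a\}$. Let $f\in C^{1,3/4}(\overline Q)$ solve $\Delta f=h(f)$ in $Q$, and put
$$v(y+se):=\min_{-a\leq s'\leq s}f(y+s'e).$$
Then $\int_QT(v)e\cdot\nabla\chi\leq0$ for every Lipschitz function $\chi\geq0$ with compact support in $Q$.
\end{Lem}
\begin{proof}
The function $v$ is Lipschitz. For small $t>0$ put $v_t:=v(\cdot-te)$ and $z:=v-v_t$ near the support of $\chi$. Then $-Ct\leq z\leq0$.

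If $z(x)<0$, then $v(x)=f(x-t'e)$ for some $t'\in[0,t)$, while $v\leq f(\cdot-t'e)$ near $x$. So $\nabla v(x)=\nabla f(x-t'e)$ if $v$ is differentiable at $x$. Consequently $|f-v|\leq Ct$ and $|\nabla f-\nabla v|\leq Ct^{3/4}$ a.e.\ on $\{z\neq0\}$. On $\{z=0\}$ we have $\nabla z=0$ a.e. Hence, almost everywhere,
\begin{align*}
\nabla f\cdot\nabla z&=\tfrac12\big(|\nabla v|^2-|\nabla v_t|^2\big)+\tfrac12|\nabla z|^2+(\nabla f-\nabla v)\cdot\nabla z\\
&\geq\tfrac12\big(|\nabla v|^2-|\nabla v_t|^2\big)-Ct^{3/2}.
\end{align*}
Also $h(f)z=H(v)-H(v_t)+o(t)$ and $z\nabla f=z\nabla v+o(t)$ uniformly. Testing the equation with $\chi z$, we obtain
$$\int\big(\chi-\chi(\cdot+te)\big)\Big(\frac12|\nabla v|^2+H(v)\Big)+\int z\,\nabla v\cdot\nabla\chi\leq o(t).$$
Divide by $t$ and let $t\to0$.
\end{proof}

Let $V_p:=\{x\in\Om:|x-p|=d(x)\}$ be the Voronoi cell of $p\in P$. For $q\neq p$ put
$$\nu_{pq}:=\frac{q-p}{|q-p|},\qquad\Pi_{pq}:=\int_{V_p\cap V_q}T(u)\nu_{pq}\,d\mathcal H^{N-1}=-\Pi_{qp}.$$
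We call $p$ and $q$ {\em neighbours} if $|p-q|\leq CL$ and
$$\dist\Big(\frac{p+q}2,P\setminus\{p,q\}\Big)\geq\frac{|p-q|}2+cL.$$

\begin{Prop}\label{prop:force}
(a) For every $\eta\in(0,1)$ and all $p\neq q$ we have $|\Pi_{pq}|\leq C_\eta\Upsilon((1-\eta)|p-q|)$.\\
(b) If $p,q$ are neighbours and $e$ is a unit vector with $e\cdot\nu_{pq}\geq c$, then
$$-\sigma_p\sigma_q\;e\cdot\Pi_{pq}\approx\Upsilon(|p-q|).$$
\end{Prop}
\begin{proof}
Let $D:=|p-q|$, $m:=(p+q)/2$ and $\nu:=\nu_{pq}$. On $V_p\cap V_q$ we have $d(x)^2=D^2/4+|x-m|^2$. So (a) follows from \eqref{eq:C1}, with $\eta/2$ in place of $\eta$, and from \eqref{eq:rates}. In (b) only the lower bound remains to be proved, and we may take $\sigma_p=1$. A quantity is called {\em negligible} if it is $O(e^{-c'L})\Upsilon(D)$ for some $c'>0$.

Let $\Sigma$ be the disc of radius $2\beta L$ about $m$ in the hyperplane bisecting $[p,q]$. Put $S:=\beta'L$ and $Q:=\{x=y+se:y\in\Sigma,\ |s|<4S\}$. Choosing first $\beta$ and then $\beta'$ small, we arrange that in $Q$:
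\begin{itemize}
\item every other point of $P$ is farther from $x$ than both $p$ and $q$, by at least $cL/2$;
\item $\partial_e|x-p|\geq c/2$ and $\partial_e|x-q|\leq-c/2$;
\item $d(x)\geq D/2+c'L$ if $|y-m|\geq\beta L$.
\end{itemize}
By Lemmas \ref{lem:size} and \ref{lem:direction}, for every fixed $\eta>0$ we have in $Q$
\begin{equation}\label{eq:signs}
\partial_eu<0<u\ \hbox{ for }s\leq-\eta L,\qquad\sigma_qu>0\hbox{ and }\sigma_q\partial_eu>0\ \hbox{ for }s\geq\eta L.
\end{equation}
Let $v$ be the running minimum of $u$ in $Q$, as in Lemma \ref{lem:running}. Then $v=u$ for $s\leq-S$. At almost every point, $(v,\nabla v)$ is the value of $(u,\nabla u)$ at some point with the same $y$.

Let $\chi_0(y)$ be a cut-off function with compact support in $\Sigma$ and bounded gradient, equal to $1$ for $|y-m|\leq\beta L$. Let $\chi_1(s)$ be $1$ for $|s|\leq2S$, $0$ for $|s|\geq3S$, and affine in between. By \eqref{eq:C1}, all terms below which contain $\nabla\chi_0$ are negligible. Put
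$$\cF_f(s):=\int_{\Sigma+se}\chi_0\,T(f)e\cdot\nu\,d\mathcal H^{N-1}.$$
By \eqref{eq:C1} and \eqref{eq:divT}, $\cF_u(s)-e\cdot\Pi_{pq}$ is negligible, uniformly in $s$.

{\em Equal signs.} Lemma \ref{lem:running} with $\chi=\chi_0\chi_1$ gives, up to a negligible error,
$$e\cdot\Pi_{pq}\leq\frac1S\int_{2S}^{3S}\cF_v(s)\,ds.$$
For $s>S$ we have $\partial_ev=0$ by \eqref{eq:signs}, and so $T(v)e\cdot\nu\leq-cH(v)\leq0$. On the segments with $|y-m|\leq1$ we have $d(x)\leq D/2+1$. There $v\geq e^{o(L)}U(D/2)$ by Lemma \ref{lem:size}(b). This proves (b) if $\sigma_q=1$.

{\em Opposite signs.} By Lemma \ref{lem:size}, $u\geq-e^{o(L)}U(|x-q|)$ in $Q$, and $-u\approx U(|x-q|)$ for $s\geq S$. Together with \eqref{eq:signs}, this shows that $v=u<0$ for $s\geq2S$. For a fixed index, apply Lemma \ref{lem:running} with $\chi=\chi_0\chi_1\min\{1,v^-/\eps\}$ and let $\eps\to0$. Note that $T(v)e\cdot\nabla v=\partial_ev\,(\frac12|\nabla v|^2-H(v))$, and that on each segment the integral of $|\partial_ev|$ over $\{-\eps<v<0\}$ equals $\eps$. Up to a negligible error we obtain
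$$e\cdot\Pi_{pq}\geq\limsup_{\eps\to0}\frac1{2\eps}\int_{\{-\eps<v<0\}}\chi_0|\partial_ev|^3\,dx.$$
It is therefore enough to find a set of $y\in\Sigma$ of measure at least $e^{o(L)}$, with $\chi_0(y)=1$, such that $\partial_eu\leq-e^{o(L)}U(D/2)$ at the first zero of $s\mapsto u(y+se)$.

Fix $\beta''>0$ so small that $B(m,3\beta''L)\subset Q$. Let $B$ be the largest open ball centred at $m-\beta''L\nu$ on which $u>0$. Let $z\in\partial B$ be a zero of $u$, and let $\mathbf n$ be the outer normal at $z$. By \eqref{eq:signs}, $B$ has radius $R=\beta''L+o(L)$, $z=m+o(L)$ and $\mathbf n-\nu\to0$.

For small fixed $\eta>0$, Lemma \ref{lem:size}(b) gives $u(z-\eta L\mathbf n)\geq e^{o(L)}U(D/2)$. A Harnack chain along the radius gives $u(z-2\mathbf n)\geq e^{-C\eta L+o(L)}U(D/2)$. Hopf's barrier in $B(z-2\mathbf n,2)$ gives $|\nabla u(z)|\geq c\,u(z-2\mathbf n)$. Since $\eta$ is arbitrary,
$$\nabla u(z)=-|\nabla u(z)|\mathbf n,\qquad|\nabla u(z)|\geq e^{o(L)}U(D/2).$$
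By the H\"older bound in \eqref{eq:C1}, there is $r=e^{o(L)}\leq1$ such that $\partial_eu\leq-\frac c2|\nabla u(z)|$ and $|\nabla u|\leq2|\nabla u(z)|$ in $B(z,r)$.

Let $|z'-z|\leq c_1r$, where $c_1>0$ is a small constant. Then $u(z'+\frac r2e)<0$. The points $z'-\frac r2e$ and $z'-\frac c2Re$ lie in $B$, so $u>0$ between them. Before the latter point, $u>0$ by \eqref{eq:signs}. Hence the first zero on the line through $z'$ lies in $B(z,r)$. These lines form the required set.
\end{proof}

\section{Proof of Theorem \ref{ThMain}}\label{sec:proof}

\subsection{The configuration}
For large $k$ put
$$L:=\log k,\qquad\theta:=\frac\pi k,\qquad n:=\Big\lfloor\frac1{4\theta}\Big\rfloor,\qquad e_\theta:=(\cos\theta,\sin\theta,0,\dots,0).$$
The positions of the bumps depend on a parameter $\mathbf t=(\ell,t_0,t_1,\dots,t_n)$ in the box
$$\cQ:=\Big[\frac L{\mu_1},\frac{10L}{\mu_0}\Big]\times[-\eps L,\eps L]^{n+1},\qquad\eps:=\frac1{100\mu_1}.$$
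Note that $|t_j|\leq\ell/100$. For $1\leq j\leq n$ define $\ell_j$ by
$$\Upsilon(\ell_j)=\frac jn\Upsilon(\ell).$$
By \eqref{eq:rates}, $0\leq\ell_j-\ell\leq\mu_0^{-1}\log(n/j)$. Hence $\ell_j=O(L)$ and $\sum_j(\ell_j-\ell)\leq n/\mu_0$. Let
$$r_0:=\frac\ell{2\sin\theta},\qquad r_j:=r_{j-1}+\ell_j+t_j,\qquad p_j:=r_je_1,\qquad q:=(r_n\cos\theta+t_0)e_\theta.$$
Let $P_+$ be the union of the $\Gamma_k$-orbits of $p_0,\dots,p_n$, let $P_-$ be the orbit of $q$, and $P:=P_+\cup P_-$. So there are $k$ spokes of positive bumps, with one negative bump between the outer ends of any two consecutive spokes. We denote by $p_j'$ the mirror image of $p_j$ in the hyperplane $\R e_\theta+(\{0\}\times\R^{N-2})$.

We have $|r_n\sin\theta-\frac34\ell|\leq\ell/400+O(1)$ and
$$|q-p_j|^2=\big(t_0+(r_n-r_j)\cos\theta\big)^2+r_j^2\sin^2\theta.$$
So for large $k$
\begin{equation}\label{eq:geometry}
\begin{gathered}
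0.74\ell\leq|q-p_n|\leq0.76\ell,\qquad(q-p_n)\cdot e_\theta=t_0,\\
|q-p_j|\geq1.2\ell+\tfrac12(n-1-j)\ell\ \hbox{ for }j<n,\qquad|p_j-p_j'|=2r_j\sin\theta\geq\ell.
\end{gathered}
\end{equation}
Distinct points of $P_+$ are at least $0.99\ell$ apart, and distinct points of $P_-$ are at least $1.4\ell$ apart. The following pairs are neighbours, with uniform constants.
\begin{itemize}
\item $p_n$ and $q$. Their midpoint is at most $0.38\ell$ from them and at least $0.6\ell$ from all other points.
\item $p_j$ and $p_j'$ for $j\leq n/2$. Their midpoint is at most $0.76\ell$ from them and at least $0.98\ell$ from all other points.
\item $p_{j-1}$ and $p_j$ for $1\leq j\leq n$. Let $D=\ell_j+t_j$. The other points of $P_+$ are at least $(D^2/4+0.9\ell^2)^{1/2}$ from the midpoint. If $j\geq n/2$, then $D/2\leq0.51\ell$, while $P_-$ is at least $r_{j-1}\sin\theta\geq0.6\ell$ from the midpoint. If $j<n/2$, then $P_-$ is at distance at least $ckL$.
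\end{itemize}

\subsection{The problem with multipliers}
Let $\Om$ be any ball centred at $0$ of radius at least $k^2$. Below, ``for large $k$'' is always meant uniformly in $\Om$. Let $X$ be the space of continuous $\Gamma_k$-invariant functions vanishing outside $\Om$. We regard $\lambda\in\R^{n+2}$ as a function $p\mapsto\lambda_p$ which is constant on each of the $n+2$ orbits in $P$. With $u_p$ and $d$ as in Section \ref{sec:interaction}, let $\cU$ be the bounded open set of all $(u,\lambda,\mathbf t)\in X\times\R^{n+2}\times\mathrm{int}\,\cQ$ such that
\begin{equation}\label{eq:U}
d_\cK(u_p)<\delta\hbox{ and }|\lambda_p|<1\hbox{ for all }p\in P,\qquad|u(x)|<s_0\hbox{ if }d(x)\geq R_0.
\end{equation}
Take $g_k$ and $R_k$ as in Section \ref{sec:bumps}, with $R_k\in(\sqrt L,\sqrt L+1)$. Put
$$\Om':=\bigcup_{p\in P}B(p,R_k),\qquad Z_\lambda:=\sum_{p\in P}\sigma_p\lambda_p\,\hat p\cdot\nabla\zeta(\cdot-p).$$
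For $\tau\in[0,1]$, let $\Phi_\tau(u,\lambda,\mathbf t)\in X\times\R^{n+2}$ have the components
\begin{gather*}
u-(1-\tau)K_\Om\big(g(u)+\mu_1^2u+Z_\lambda\big)-\tau K_{\Om'}\big(g_k(u)+\mu_1^2u+Z_\lambda\big),\\
\int u_p\,\hat p\cdot\nabla\zeta,\qquad p=p_0,\dots,p_n,q.
\end{gather*}

\begin{Lem}\label{lem:apriori}
Let $k\to\infty$, and let $(u,\lambda,\mathbf t)\in\overline\cU$ be zeros of $\Phi_\tau$, with arbitrary $\tau$ and $\Om$. Then (H3) holds, and so do the strict inequalities \eqref{eq:U} for large $k$.
\end{Lem}
\begin{proof}
The functions $u$ are uniformly bounded, and
$$-\Delta u_p=(1-\tau)g(u_p)+\tau g_k(u_p)+\lambda_p\hat p\cdot\nabla\zeta\quad\hbox{in }B_{R_k}.$$
The stabilizer of $p$ in $\Gamma_k$ fixes only the line $\R p$, so $\int u_p\nabla\zeta=0$. Elliptic estimates and Lemma \ref{lem:isolated} give (H3) and $\lambda_p\to0$, for any choice of $p$.

Suppose that $|u(x)|=s_0$ and $d(x)\geq R_0$ along a subsequence. By (H3) and the choice of $R_0$, $d(x)\to\infty$. For $|s|\leq s_0$, both $|g(s)+\mu_1^2s|$ and $|g_k(s)+\mu_1^2s|$ are at most $(\mu_1^2-\mu_0^2)s_0$. The kernels of $K_\Om$ and $K_{\Om'}$ are dominated by the fundamental solution of $-\Delta+\mu_1^2$, whose integral is $\mu_1^{-2}$. Hence $|u(x)|\leq(1-\mu_0^2/\mu_1^2)s_0+o(1)$, a contradiction.
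\end{proof}

\subsection{Balance of forces}
On $\overline\cU$ define $F_p:=-\lambda_p\,\hat p\cdot A(u_p)\hat p$ and $\cB:=(\cB_*,\cB_0,\dots,\cB_n)$, where
$$\cB_*:=-F_q-\sum_{i=0}^nF_{p_i},\qquad\cB_0:=-F_q,\qquad\cB_j:=\sum_{i<j}F_{p_i}\quad(1\leq j\leq n).$$
The map $\cB$ is continuous and bounded. By \eqref{eq:near}, it vanishes if and only if $\lambda=0$.

\begin{Prop}\label{prop:signs}
For large $k$, every zero of $\Phi_0$ in $\overline\cU$ has the following properties.\\
(a) If $|t_j|=\eps L$ for some $0\leq j\leq n$, then $t_j\cB_j>0$.\\
(b) $\cB_*<0$ if $\ell=L/\mu_1$, and $\cB_*>0$ if $\ell=10L/\mu_0$.
\end{Prop}
\begin{proof}
Consider any sequence of zeros with $k\to\infty$. They solve $-\Delta u=g(u)+Z_\lambda$ in $\Om$, and (H1)--(H3) hold by Lemma \ref{lem:apriori}. Integrating \eqref{eq:divT} over $V_p$, we get
$$F_p=\sum_{p'\neq p}\hat p\cdot\Pi_{pp'}+O(e^{-ck^2}).$$
The error term comes from $\partial\Om$ and is estimated by \eqref{eq:C1}. The leading terms below are bounded from below by powers of $k^{-1}$, so we omit it.

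Consider the open wedge between the mirrors through $e_1$ and $e_\theta$. By reflection, the points of $P$ nearest to a point of this wedge are among $p_0,\dots,p_n,q$. So, up to symmetry, the only faces of positive area are those between $p_{j-1}$ and $p_j$, between $p_j$ and $q$, between $p_j$ and $p_j'$, and between consecutive points of $P_-$. Faces of the last two kinds lie in mirrors. There $\partial_\nu u=0$, and hence $T(u)\nu=-(\frac12|\nabla u|^2+H(u))\nu$. Write their fluxes as $-\omega_j\nu$ and $-\omega\nu$ respectively, with $\omega_j,\omega\geq0$. Put $f_j:=-e_1\cdot\Pi_{p_{j-1}p_j}$, $f_0:=f_{n+1}:=0$ and $\Pi_j:=\Pi_{p_jq}$. Then
\begin{equation}\label{eq:balance}
F_{p_j}=f_j-f_{j+1}+2\omega_j\sin\theta+2e_1\cdot\Pi_j,\qquad F_q=2\omega\sin\theta-2e_\theta\cdot\sum_{j=0}^n\Pi_j.
\end{equation}

We estimate these terms by Proposition \ref{prop:force}. First, $f_j\approx\Upsilon(\ell_j+t_j)$ for $1\leq j\leq n$. Next, $\omega_i\leq e^{o(L)}\Upsilon(\ell)$ for all $i$. For $i\leq n/L$ we have $2r_i\sin\theta=\ell+O(1)$, and so $\omega_i\approx\Upsilon(\ell)$. At least $j/(2L)$ of the indices $i<j$ are of this kind. Hence
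\begin{equation}\label{eq:hoop}
2\sin\theta\sum_{i<j}\omega_i\approx\frac jn\Upsilon(\ell)\qquad(1\leq j\leq n+1).
\end{equation}
Finally $\omega\leq C\Upsilon(1.1\ell)$, and by \eqref{eq:geometry}
\begin{equation}\label{eq:far}
\sum_{i<j}|\Pi_i|\leq Ce^{-(n-j)}\Upsilon(1.1\ell)\leq Ce^{-cL}\frac jn\Upsilon(\ell)\qquad(1\leq j\leq n).
\end{equation}

For $1\leq j\leq n$, formulas \eqref{eq:balance}--\eqref{eq:far} and the definition of $\ell_j$ give
$$\cB_j=e^{o(L)}\Upsilon(\ell_j)-e^{o(L)}\Upsilon(\ell_j+t_j).$$
By \eqref{eq:rates}, this has the sign of $t_j$ when $|t_j|=\eps L$.

If $t_0=\pm\eps L$, then $\pm e_\theta\cdot\nu_{p_nq}\geq c$ by \eqref{eq:geometry}. Hence $\pm e_\theta\cdot\Pi_n\approx\Upsilon(|q-p_n|)$. The other terms of $F_q$ are $O(\Upsilon(1.1\ell))$, so $\pm\cB_0>0$. This proves (a).

Write $e_\theta-e_1=2\sin(\theta/2)e$. Then $|e|=1$ and $e\cdot\nu_{p_nq}\geq1/2$. Summing \eqref{eq:balance}, we obtain
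\begin{align*}
\cB_*&=4\sin(\theta/2)\,e\cdot\sum_{j=0}^n\Pi_j-2\sin\theta\Big(\omega+\sum_{j=0}^n\omega_j\Big)\\
&=k^{-1+o(1)}\Upsilon(|q-p_n|)-k^{o(1)}\Upsilon(\ell).
\end{align*}
By \eqref{eq:rates} and \eqref{eq:geometry}, the ratio $\Upsilon(|q-p_n|)/\Upsilon(\ell)$ is at most $k^{0.26}$ if $\ell=L/\mu_1$, and at least $k^{2.4}$ if $\ell=10L/\mu_0$. This proves (b).
\end{proof}

\subsection{Conclusion}\mbox{}

\begin{altproof}{Theorem \ref{ThMain}}
Let $k$ be large and let $\mathbf t^0$ be the centre of $\cQ$. The map $(\Phi_0,\cB)$ is a compact perturbation of the identity on $\overline\cU$. By Lemma \ref{lem:apriori}, a zero of $\Phi_0$ on $\partial\cU$ has $\mathbf t\in\partial\cQ$. By Proposition \ref{prop:signs}, at such a point some component of $\cB$ and the same component of $\mathbf t-\mathbf t^0$ are nonzero and of equal sign. The linear homotopy and the reduction property of the degree give
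$$\deg\big((\Phi_0,\cB),\cU,0\big)=\deg\big((\Phi_0,\mathbf t-\mathbf t^0),\cU,0\big)=\deg\big(\Phi_0(\cdot,\cdot,\mathbf t^0),\cU^0,0\big),$$
where $\cU^0$ is the slice of $\cU$ at $\mathbf t^0$. By Lemma \ref{lem:apriori} we may replace $\Phi_0$ by $\Phi_1$ in the last expression.

By the reduction property again, we may then restrict ourselves to functions vanishing outside $\Om'$, which is a disjoint union of balls. Such a function is determined by the $n+2$ functions $u_{p_0},\dots,u_{p_n},u_q$ on $B_{R_k}$. After a rotation of the last one, $\Phi_1$ becomes the product of $n+2$ copies of $\Psi_k$, and its domain becomes $\cV_k^{n+2}$. By Proposition \ref{prop:degree} the degree is odd. Hence $(\Phi_0,\cB)$ has a zero in $\cU$. At this zero $\lambda=0$, so $-\Delta u=g(u)$ in $\Om$.

Keep $k$ fixed and let the radius of $\Om$ tend to infinity. Along a subsequence the parameters $\mathbf t$ converge, and the solutions converge in $C^1_{loc}$ to a $\Gamma_k$-invariant entire solution $u_k$. It satisfies \eqref{eq:U} with weak inequalities. By Lemma \ref{lem:size}(a),
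\begin{equation}\label{eq:decay}
|u_k(x)|\leq Ce^{-c\,d(x)}
\end{equation}
with constants independent of $k$. So $u_k$ solves \eqref{eq}. By \eqref{eq:near} it changes sign, and
\begin{equation}\label{eq:negative}
P_-\subset\{u_k<-s_0\}\subset\bigcup_{p\in P_-}B(p,R_0).
\end{equation}

The Pohozaev identity gives $NJ(u_k)=|\nabla u_k|_2^2=\int g(u_k)u_k$. By \eqref{eq:decay} this is at most $C\,\#P$. By the lower bound for $A$ in \eqref{eq:near}, each ball $B(p,R_0)$ contributes at least some $c>0$ to $|\nabla u_k|_2^2$. Since $\#P=k(n+2)$, we obtain (b).

It remains to prove (a). An isometry preserving $u_k$ fixes the barycentre of $u_k^2$, which is the origin, and commutes with the matrix $\int u_k^2\,x\otimes x\,dx$. By $\Gamma_k$-invariance this matrix is scalar on each factor of $\R^2\times\R^{N-2}$. The first scalar is at least $ck^4$, and by \eqref{eq:decay} the second is at most $Ck^2$. So for large $k$ the symmetry group of $u_k$ is $\Gamma'\times\cO(N-2)$, where $\Gamma'\subset\cO(2)$ is a closed group containing $D_k$. If $\Gamma'\neq D_k$, then $\Gamma'$ contains a rotation by an angle in $[2\theta/3,\theta]$. This rotation moves $q$ to a point at distance at least $cL$ from $P_-$, which contradicts \eqref{eq:negative}.
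\end{altproof}

\end{document}
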